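\documentclass[reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\PM}{\mathcal P(M)}
\newcommand{\F}{\mathcal F}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Harmonic Interpolation of Measures]{Uniqueness, Regularity and Brunn-Minkowski\\ for the Harmonic Interpolation of Measures}
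\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove uniqueness for harmonic maps into the Wasserstein space of a compact manifold or a Euclidean convex body, provided the boundary values are absolutely continuous on a set of positive measure. We also prove that these maps are H\"older continuous when the domain has dimension at most five, with estimates independent of the target, and that five is sharp. This gives a canonical harmonic interpolation of non-convex sets, which satisfies a Brunn-Minkowski inequality when the Ricci curvature is non-negative.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Interpolation of Sets}

Two non-empty compact sets $A_0,A_1\subset\R^m$ are joined by their Minkowski combinations, and the Brunn-Minkowski Theorem states that
\begin{equation}\label{eq:BM}
\vol\big((1-t)A_0+tA_1\big)^{1/m}\ge(1-t)\vol(A_0)^{1/m}+t\vol(A_1)^{1/m}.
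\end{equation}
Ross and Witt Nystr\"om \cite{RW1} replace $[0,1]$ by a smoothly bounded domain $\Omega\subset\R^n$. To a continuous family of compact convex sets $C_\tau$, $\tau\in\partial\Omega$, they associate the set integral
\begin{equation}\label{eq:setintegral}
C_x:=\int_{\partial\Omega}C_\tau\,d\omega_x(\tau),
\end{equation}
where $\omega_x$ is harmonic measure. They prove that $\log\vol(C_x)$, and in \cite{RW2} that $\vol(C_x)^{1/m}$, is superharmonic. They leave two matters for later: a counterpart of elliptic regularity, and an extension to Riemannian manifolds.

Formula \eqref{eq:setintegral} has no meaning on a manifold. It is also confined to convex sets in a way that \eqref{eq:BM} is not. When $n\ge2$ harmonic measure has no atoms, so even a constant family is interpolated by its convex hull.

For two sets, both restrictions disappear if one follows McCann \cite{Mc97,CMS} and joins the uniform measures on $A_0$ and $A_1$ by a Wasserstein geodesic. Over $\Omega$ the corresponding object is a harmonic map into the Wasserstein space, a notion due to Brenier \cite{Br03} and developed by Lavenant \cite{La}. Such maps exist. To serve as an interpolation they should also be determined by their boundary values and vary continuously with $x$. These two questions are the subject of this paper.

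\subsection{Interpolation of Measures}

Throughout, $\Omega\subset\R^n$ is open, bounded and connected with smooth boundary, and $M$ is a compact connected Riemannian manifold of dimension $m$ whose boundary is empty or strictly convex. We write $\PM$ for the probability measures on $M$, $W$ for the quadratic Wasserstein distance, and $\nu(f):=\int f\,d\nu$.

A \emph{velocity} for a Borel map $\mu:\Omega\to\PM$ is an $n$-tuple of Borel fields $v_i(x,y)\in T_yM$, square integrable for $d\mu_x\,dx$, such that
\begin{equation}\label{eq:continuity}
\partial_i\,\mu_x(f)=\int_M\langle\nabla f,v_i(x,\cdot)\rangle\,d\mu_x\quad\text{weakly on $\Omega$, for all }f\in C^1(M).
\end{equation}
The \emph{energy} of $\mu$ is
$$E(\mu):=\inf_v\int_\Omega\int_M\sum_i|v_i|^2\,d\mu_x\,dx.$$
If it is finite the infimum is attained, and we denote the inner integral for the minimal velocity by $e_\mu(x)$. In that case each $\mu(f)$ lies in $H^1(\Omega)$, and the traces of these functions define the \emph{trace} $\gamma:\partial\Omega\to\PM$ of $\mu$.

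\begin{definition}
A map $\mu$ of finite energy is \emph{harmonic} if it minimizes $E$ among the maps with the same trace $\gamma$. We then call $\mu$ a \emph{harmonic interpolation} of $\gamma$.
\end{definition}

A harmonic interpolation exists whenever $\gamma$ is the trace of a map of finite energy, for instance when $\gamma$ is Lipschitz. For $\Omega=(0,1)$ it is a Wasserstein geodesic. The original setting of \cite{Br03,La}, in which $M$ is a convex body in $\R^m$, reduces to the case of a ball (Remark \ref{rmk:existence}).

Uniqueness is stated as an open question in \cite{La}. Our first theorem answers it.

\begin{theorem}[Uniqueness]\label{thm:unique}
Let $\mu^0$ and $\mu^1$ be harmonic interpolations of the same $\gamma$. Then $\mu^0=\mu^1$ almost everywhere, provided that one of the following holds:
\begin{enumerate}
\item $\gamma_\tau$ is absolutely continuous for $\tau$ in a subset of $\partial\Omega$ of positive measure;
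\item $\mu^0_x=\mu^1_x$ for $x$ in a subset of $\Omega$ of positive measure.
\end{enumerate}
\end{theorem}

For $n=1$, case (1) is the uniqueness of the geodesic when one endpoint is absolutely continuous, which comes from the theorem of Brenier and McCann \cite{Br91,Mc01}. Some hypothesis is needed, since optimal plans between atomic measures need not be unique. Case (2) shows that, whatever its trace, a harmonic map is the only harmonic interpolation of its own boundary values on each smooth $\Omega'\Subset\Omega$.

\subsection{Elliptic Regularity}

The regularity theory of harmonic maps into metric spaces \cite{KS} rests on an upper curvature bound, which $\PM$ lacks when $m\ge2$. There is nevertheless an interior estimate, and it does not depend on $M$ at all.

\begin{theorem}[Regularity]\label{thm:regular}
Let $n\ge2$ and let $\mu:\Omega\to\PM$ be harmonic.
\begin{enumerate}
\item We have $\sqrt{e_\mu}\in H^1_{loc}(\Omega)$, and for all $\eta\in C_c^\infty(\Omega)$
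$$\int\eta^2\,|\nabla\sqrt{e_\mu}|^2\le(n-1)\int|\nabla\eta|^2e_\mu.$$
\item Suppose $n\le5$ and put $\alpha=(6-n)/5$. After a change on a null set, $\mu$ is locally $\alpha$-H\"older. If $B_{2r}(x_0)\subset\Omega$ and $x,x'\in B_r(x_0)$ then
$$W(\mu_x,\mu_{x'})\le C\Big(\frac{|x-x'|}{r}\Big)^{\alpha}\Big(r^{2-n}\int_{B_{2r}(x_0)}e_\mu\Big)^{1/2},$$
where $C$ is an absolute constant. For $n=2$ this holds for every $\alpha\in(0,1)$, with $C=C(\alpha)$.
\end{enumerate}
\end{theorem}

For comparison, an ordinary energy minimizing map into a compact manifold can be discontinuous as soon as $n=3$, the standard example being $x/|x|$ \cite{BCL,Lin}. Allowing mass to split therefore postpones singularities by three dimensions. It postpones them no further.

\begin{theorem}[Sharpness of the Dimension]\label{thm:sharp}
Let $n\ge6$ and let $\Omega$ be the unit ball.
\begin{enumerate}
\item For $M=S^{n-1}$, the only harmonic interpolation of $\gamma_\tau=\delta_\tau$ is the discontinuous map $\mu_x=\delta_{x/|x|}$.
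\item There are Euclidean balls $M_N$ and harmonic maps $\mu^N:\Omega\to\mathcal P(M_N)$, with uniformly Lipschitz traces and bounded energies, that have no common modulus of continuity on any neighbourhood of the origin.
\end{enumerate}
\end{theorem}

\subsection{The Brunn-Minkowski Theorem}

We return to sets. Let $A_\tau\subset M$ be compact sets of positive volume whose uniform probability measures $\gamma_\tau$ form the trace of a map of finite energy. By Theorem \ref{thm:unique} they have exactly one harmonic interpolation $\mu$, and we put
$$A_x:=\supp\mu_x.$$
When $n\le5$ we use the continuous representative, so that $A_x$ is defined for every $x\in\Omega$. A constant family of measures is interpolated by itself, so no convexification takes place.

\begin{theorem}[Brunn-Minkowski Inequality for Non-Convex Sets]\label{thm:BM}
The following hold for almost every $x\in\Omega$, and for every $x$ if $n\le5$.
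\begin{enumerate}
\item If $\Ric_M\ge0$ then
$$\vol(A_x)^{1/m}\ge\int_{\partial\Omega}\vol(A_\tau)^{1/m}\,d\omega_x(\tau).$$
\item If $M$ is a Euclidean ball and $C_\tau\supset A_\tau$ is a continuous family of compact convex sets, then $A_x$ is contained in the set $C_x$ of \eqref{eq:setintegral}.
\end{enumerate}
\end{theorem}

So for convex data of this kind, the lower bound on $\vol(C_x)$ given by \cite{RW1,RW2} is already achieved by a canonical subset of $C_x$.

\subsection{Comparison with other work}

Brenier \cite{Br03} introduced the energy $E$ and its dual problem, and the same energy appears in \cite{SGB}. Lavenant \cite{La} identified it with the Korevaar-Schoen energy and solved the Dirichlet problem for Lipschitz data. He described the solutions in special cases, notably for $m=1$ and for elliptically contoured measures. He also showed that a map of finite energy need not be a superposition of maps $\Omega\to M$ with the same total energy, so the classical theory cannot simply be applied sheet by sheet. We know of no earlier uniqueness or continuity theorem for general data when $n,m\ge2$.

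That displacement convex functionals are subharmonic along harmonic maps is due to Lavenant \cite{La} and to Lavenant, Monsaingeon, Tamanini and Vorotnikov \cite{LMTV}. The device of running a gradient flow for a time depending on the point goes back to Daneri and Savar\'e \cite{DS}. Lemma \ref{lem:flow} and Proposition \ref{prop:max} below are versions of these results, proved here in the form we need. In particular, the volume bound of Theorem \ref{thm:BM}(1) at almost every point is essentially contained in \cite{La,LMTV}. What we add there is that the sets are canonical, are defined everywhere when $n\le5$, and lie inside \eqref{eq:setintegral}.

The new step in the proof of uniqueness is that the Jensen-Shannon divergence between two solutions does not depend on $x$. The argument is related to the commutator estimates of DiPerna-Lions \cite{DL}, with heat regularization as in Ambrosio-Trevisan \cite{AT}. Here minimality takes the place of a Sobolev bound on the vector field.

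The new step in the proof of regularity is a second variation inequality, obtained by averaging $\mu$ over small spheres and letting these spheres rotate. The rotation has no analogue for single-valued maps. Testing a stability inequality against a power of $|x|$ is a familiar technique, used for example by Cabr\'e, Figalli, Ros-Oton and Serra \cite{CFRS} for stable solutions of semilinear equations. A dimensional threshold similar to Theorem \ref{thm:sharp}(1) was found by J\"ager and Kaul \cite{JK} for the equator map.

\subsection{Future Directions}

The dimension of $M_N$ in Theorem \ref{thm:sharp}(2) tends to infinity. We have not been able to decide whether continuity holds for $n\ge6$ when $M$ is a fixed Euclidean ball. The exponent $(6-n)/5$ is chosen for simplicity and is not optimal, and we do not treat continuity up to the boundary.

\subsection{Organization}

The facts we need from optimal transport are collected in \S\ref{sec:background}. In \S\ref{sec:target} we perturb a harmonic map by gradient flows, and in \S\ref{sec:unique} we deduce Theorem \ref{thm:unique}. The second variation inequality is derived in \S\ref{sec:domain} and applied to Theorem \ref{thm:regular} in \S\ref{sec:regular}. These two sections are independent of the previous two. Theorem \ref{thm:sharp} is proved in \S\ref{sec:example} and Theorem \ref{thm:BM} in \S\ref{sec:sets}.

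\section{Background on Measure-Valued Maps}\label{sec:background}

\subsection{Basics}

Fix a countable dense $\mathbb Q$-subspace $\mathcal D\subset C^1(M)$. For small $s>0$ let $\Omega_s=\{x\in\Omega:\dist(x,\partial\Omega)>s\}$, and let $\tau_s\in\partial\Omega_s$ be the point on the inner normal at $\tau\in\partial\Omega$. Limits as $s\to0$ are always taken outside a null set of values of $s$. The following facts are standard (compare \cite{La}).

\begin{proposition}\label{prop:basics}\
\begin{enumerate}
\item (Duality) Suppose $\mu(f)\in H^1(\Omega)$ for all $f\in\mathcal D$. Then $\mu$ has finite energy if and only if
$$\sum_i\sup_{f\in\mathcal D}\big\{2\partial_i\mu_x(f)-\mu_x(|\nabla f|^2)\big\}$$
is integrable, and this function is then $e_\mu$. In particular $e_\mu$ is convex in $\mu$, and $e_\mu(x)\le\sum_i\int|v_i|^2d\mu_x$ almost everywhere for any velocity $v$.
\item (Lines) The map $\mu$ has finite energy if and only if, for each $i$, it agrees almost everywhere on almost every line in the $i$-th coordinate direction with a locally absolutely continuous curve in $(\PM,W)$, and the speeds $|\partial_i\mu|$ of these curves lie in $L^2(\Omega)$. In that case $e_\mu=\sum_i|\partial_i\mu|^2$.
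\item (Chain rule) If $\mu$ has velocity $v$ and trace $\gamma$, and $f\in C^1(\overline\Omega\times M)$, then $\mu_x(f(x,\cdot))$ lies in $H^1(\Omega)$. Its trace is $\gamma_\tau(f(\tau,\cdot))$ and its derivatives are $\int(\partial_{x_i}f+\langle\nabla_yf,v_i\rangle)\,d\mu_x$.
\item (Boundary values) If $\mu$ has finite energy and trace $\gamma$, then $\mu_{\tau_s}\to\gamma_\tau$ for almost every $\tau$, and
$$\int_{\partial\Omega}W^2(\mu_{\tau_s},\gamma_\tau)\,d\tau=o(s).$$
\end{enumerate}
\end{proposition}

\begin{proof}
Statement (1) is the Riesz representation theorem in the closure of the gradients in $L^2(\mu_x)$. For $n=1$, statement (2) is the description of absolutely continuous curves by the continuity equation \cite[Theorem 8.3.1]{AGS}, which passes to manifolds by isometric embedding \cite{AG}. The general case follows by restricting the functions $\mu(f)$, $f\in\mathcal D$, to lines. For (3), approximate $f$ in $C^1$ by sums of products. For (4), apply the case $n=1$ to the normal segments. Along these the speed is at most $\sqrt{e_\mu}$, so the integral is at most $Cs\int_{\Omega\setminus\Omega_s}e_\mu$.
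\end{proof}

\begin{remark}\label{rmk:existence}
Existence of minimizers follows from Rellich's theorem for the functions $\mu(f)$ and the lower semicontinuity given by (1), as in \cite{Br03,La}.

A Lipschitz $\gamma$ has a Lipschitz extension, as follows. Let $\Sigma$ be a component of $\partial\Omega$. By convexity of $W^2$, the map $q\mapsto\int\gamma\,dq$ from $\mathcal P(\Sigma)$ to $\PM$ is Lipschitz. The map $\tau\mapsto\delta_\tau$ is Lipschitz homotopic to a constant in $\mathcal P(\Sigma)$: use the heat kernel at time $s^2$ for $0\le s\le1$, and then interpolate linearly. This extends $\gamma$ over a collar of each component, and the resulting constants can be joined by geodesics.

Finally, the nearest point projection onto a convex body $D\subset\R^m$ does not increase energy, by (2). Hence a harmonic map into $\mathcal P(D)$ is harmonic as a map into $\PM$ for every ball $M\supset D$.
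\end{remark}

\subsection{Gradient Flows}

Let $\F:\PM\to\R\cup\{\infty\}$ be lower semicontinuous and finite on a dense set, and let $\kappa\ge0$. By a \emph{$\kappa$-flow} of $\F$ we mean a continuous semigroup $S_t$ on $\PM$ that satisfies the evolution variational inequality
$$\frac12\frac{d^+}{dt}W^2(S_t\nu,\sigma)-\frac\kappa2W^2(S_t\nu,\sigma)\le\F(\sigma)-\F(S_t\nu)\quad\text{for }t>0.$$
We use the following consequences \cite[Theorem 3.5]{MS}. As $t$ decreases to $0$, $\F(S_t\nu)$ increases to $\F(\nu)$. Since $\PM$ is compact, $S_t\nu$ and $\F(S_t\nu)$ are Lipschitz in $(t,\nu)$ on $[t_0,t_1]\times\PM$ whenever $0<t_0<t_1$. Finally, with $k(t):=\int_0^t\exp(-\kappa s)\,ds$,
\begin{gather}
W(S_t\nu,S_t\sigma)\le\exp(\kappa t)\,W(\nu,\sigma),\label{eq:contraction}\\
\exp(-\kappa t)\,W^2(S_t\nu,\sigma)+2k(t)\big(\F(S_t\nu)-\F(\sigma)\big)\le W^2(\nu,\sigma).\label{eq:EVI}
\end{gather}

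Our $M$ is a compact Alexandrov space with curvature bounded below. On such a space, a theorem of Gigli and Ohta \cite{GO} (see also \cite{Sa}) gives a $\kappa$-flow for every $\F$ as above that is $(-\kappa)$-convex. This means that any two measures are joined by some geodesic $\nu_t$ with
$$\F(\nu_t)\le(1-t)\F(\nu_0)+t\F(\nu_1)+\tfrac\kappa2\,t(1-t)W^2(\nu_0,\nu_1).$$

\subsection{Two examples of functionals}

Fix $K\ge0$ with $\Ric_M\ge-K$. The entropy $\Ent(\rho\vol)=\int\rho\log\rho$ has a $K$-flow, namely the (Neumann) heat semigroup $H_t$ \cite{CMS,GKO}. The heat kernel is smooth, positive and at most $C(1+t^{-m/2})$, so
\begin{equation}\label{eq:entropybound}
|\Ent(H_t\nu)|\le C(1+|\log t|)\quad\text{for all }\nu\in\PM.
\end{equation}

We also need a bounded functional. For $\epsilon>0$ the function $U_\epsilon(r):=-r(\epsilon+r)^{-1/m}$ is decreasing and strictly convex on $[0,\infty)$, and is $o(r)$ at infinity. Set
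$$\F_\epsilon(\nu):=\int_MU_\epsilon(\rho)\,d\!\vol,$$
where $\rho$ is the density of the absolutely continuous part of $\nu$. This is bounded, and it is lower semicontinuous by \cite[Theorem 29.20]{Vi}.

\begin{lemma}\label{lem:renyi}
The functional $\F_\epsilon$ has a $\kappa$-flow with $\kappa=K\epsilon^{-1/m}$.
\end{lemma}

\begin{proof}
We check that it is $(-\kappa)$-convex. Suppose first that $\nu_0,\nu_1$ are absolutely continuous, and let $\nu_t=(T_t)_*\nu_0=\rho_t\vol$ be the geodesic. For $\nu_0$-almost every $y$, the function $\ell(t)=\log\rho_t(T_ty)$ satisfies the Jacobian inequality
$$\ell''\ge\tfrac1m(\ell')^2-K\dist(y,T_1y)^2;$$
see \cite{CMS} or \cite[Chapter 14]{Vi}. We have $\F_\epsilon(\nu_t)=\int\Psi(\ell(t))\,d\nu_0$ with $\Psi(\ell)=-(\epsilon+\exp\ell)^{-1/m}$. Since $0\le\Psi'\le\epsilon^{-1/m}$ and $\Psi''+\Psi'/m\ge0$, we get $(\Psi\circ\ell)''\ge-\kappa\dist(y,T_1y)^2$. Integrating gives the required inequality.

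For general endpoints, apply $H_{1/j}$ to their singular parts. This does not increase $\F_\epsilon$, because $U_\epsilon$ is decreasing. A subsequence of the resulting geodesics converges, and lower semicontinuity gives the inequality for the limit.
\end{proof}

\section{Variations in the Target}\label{sec:target}

In this section $\mu$ is harmonic with trace $\gamma$.

\begin{lemma}\label{lem:flow}
Let $S_t$ be a $\kappa$-flow of $\F\ge0$, and let $\phi\in C^\infty(\overline\Omega)$ be positive on $\Omega$ and zero on $\partial\Omega$. Put $\tilde\mu_x=S_{\phi(x)}\mu_x$ and $F(x)=\F(\tilde\mu_x)$. Then $\tilde\mu$ has locally finite energy, $F\in H^1_{loc}(\Omega)$, and
\begin{equation}\label{eq:D}
D:=\exp(2\kappa\phi)\,e_\mu-e_{\tilde\mu}-2\nabla\phi\cdot\nabla F\ge0\quad\text{almost everywhere.}
\end{equation}
If moreover $F\in L^1(\Omega)$ and $\beta:=\limsup_{s\to0}\int_{\partial\Omega_s}F|\nabla\phi|$ is finite, then
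\begin{equation}\label{eq:Dintegrated}
\int_\Omega D\le\int_\Omega(\exp(2\kappa\phi)-1)\,e_\mu+2\int_\Omega F\Delta\phi+2\beta.
\end{equation}
\end{lemma}

\begin{proof}
The first two claims follow from Proposition \ref{prop:basics}(2) and the Lipschitz properties of the flow. Take two points $x,x'$, labelled so that $h=\phi(x)-\phi(x')\ge0$. Apply \eqref{eq:EVI} with $t=h$, $\nu=S_{\phi(x')}\mu_x$ and $\sigma=\tilde\mu_{x'}$, and then \eqref{eq:contraction}. This gives
$$\exp(-\kappa h)W^2(\tilde\mu_x,\tilde\mu_{x'})+2k(h)\big(F(x)-F(x')\big)\le\exp(2\kappa\phi(x'))\,W^2(\mu_x,\mu_{x'}).$$
Divide by $|x-x'|^2$ and let one point tend to the other along a line in the $i$-th direction. As $k(h)=h+O(h^2)$, we obtain for either labelling
$$|\partial_i\tilde\mu|^2+2\,\partial_i\phi\,\partial_iF\le\exp(2\kappa\phi)|\partial_i\mu|^2$$
almost everywhere. Summing over $i$ gives \eqref{eq:D}.

Integration by parts now shows, for almost every small $s$, that
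$$\int_{\Omega_s}(D+e_{\tilde\mu})\le\int_{\Omega_s}\exp(2\kappa\phi)e_\mu+2\int_{\Omega_s}F\Delta\phi+2\int_{\partial\Omega_s}F|\nabla\phi|.$$
Letting $s\to0$, we see that $\tilde\mu$ has finite energy on $\Omega$. Its trace is $\gamma$, by Proposition \ref{prop:basics}(4) and continuity of the flow. Hence $E(\tilde\mu)\ge E(\mu)$, and \eqref{eq:Dintegrated} follows.
\end{proof}

Let $G[e_\mu]\in W_0^{1,1}(\Omega)$ denote the Green potential of $e_\mu$, so that $-\Delta G[e_\mu]=e_\mu$.

\begin{proposition}[Maximum Principle]\label{prop:max}
If $\F$ is bounded and has a $\kappa$-flow, then for almost every $x$
$$\F(\mu_x)\le\int_{\partial\Omega}\F(\gamma_\tau)\,d\omega_x(\tau)+\kappa\,G[e_\mu](x).$$
\end{proposition}

\begin{proof}
We may assume $\F\ge0$. Take a non-zero $w\in C^\infty_c(\Omega)$ with $w\ge0$, and solve $-\Delta\psi=w$ with $\psi=0$ on $\partial\Omega$. By Hopf's lemma $\psi\ge c\dist(\cdot,\partial\Omega)$ for some $c>0$.

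We apply Lemma \ref{lem:flow} with $\phi=t\psi$ and $t>0$. From \eqref{eq:EVI},
$$F(\tau_s)\le\F(\gamma_\tau)+\frac{W^2(\mu_{\tau_s},\gamma_\tau)}{2k(tcs)},$$
so Proposition \ref{prop:basics}(4) gives $\beta\le t\int_{\partial\Omega}\F(\gamma)|\nabla\psi|$. Divide \eqref{eq:Dintegrated} by $2t$ and let $t\to0$. By dominated convergence,
$$\int_\Omega w\,\F(\mu)\le\int_{\partial\Omega}\F(\gamma)|\nabla\psi|+\kappa\int_\Omega\psi\,e_\mu.$$
By Green's formula, this is the desired inequality tested against $w$.
\end{proof}

The next statement says that the heat flow removes very little energy from a harmonic map.

\begin{proposition}\label{prop:heat}
For each $\Omega'\Subset\Omega$ there is a constant $C$ such that
$$\int_{\Omega'}\big(\exp(2Kt)\,e_\mu-e_{H_t\mu}\big)\le Ct|\log t|\quad\text{for }0<t<\tfrac12.$$
\end{proposition}

\begin{proof}
Choose $\psi\in C^\infty(\overline\Omega)$ with $0<\psi\le1$ on $\Omega$, equal to $1$ near $\overline{\Omega'}$ and to $\dist(\cdot,\partial\Omega)^2$ near $\partial\Omega$. Apply Lemma \ref{lem:flow} with $\phi=t\psi$ and $\F=\Ent+\log\vol(M)\ge0$. By \eqref{eq:entropybound},
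$$F\le C(|\log t|+|\log\psi|).$$
Thus $\int F\le C|\log t|$. For fixed $t$ the integral over $\partial\Omega_s$ is $O(s|\log s|)$, so $\beta=0$. Hence $\int_\Omega D\le Ct|\log t|$. This proves the claim, because $D\ge0$ on $\Omega$ and $D=\exp(2Kt)e_\mu-e_{H_t\mu}$ on $\Omega'$.
\end{proof}

\section{The Uniqueness Theorem}\label{sec:unique}

The \emph{Jensen-Shannon divergence} of $\nu^0,\nu^1\in\PM$ is
$$J(\nu^0,\nu^1):=\frac12\sum_{j=0,1}\int\log\frac{d\nu^j}{d\nu}\,d\nu^j,\qquad\nu=\frac{\nu^0+\nu^1}2.$$
It takes values in $[0,\log2]$, vanishes only if $\nu^0=\nu^1$, and is at most the total variation norm $\|\nu^0-\nu^1\|$. Relative entropy is lower semicontinuous and does not increase under $H_t$. Therefore $J(H_t\nu^0,H_t\nu^1)\to J(\nu^0,\nu^1)$ as $t\to0$.

\begin{proposition}\label{prop:constant}
If $\mu^0,\mu^1$ are harmonic with the same trace, then $J(\mu^0_x,\mu^1_x)$ is almost everywhere equal to a constant.
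\end{proposition}

\begin{proof}
Put $\mu=(\mu^0+\mu^1)/2$. By convexity $e_\mu\le(e_{\mu^0}+e_{\mu^1})/2$. Since $\mu^0$ and $\mu^1$ are minimizers, $\mu$ is harmonic and
\begin{equation}\label{eq:equality}
e_\mu=\tfrac12(e_{\mu^0}+e_{\mu^1})\quad\text{almost everywhere.}
\end{equation}

Fix $t>0$. Let $\rho^j(x,\cdot)$ and $\rho(x,\cdot)$ be the densities of $H_t\mu^j_x$ and $H_t\mu_x$, and set
$$J_t(x):=\frac12\sum_j\int_M\rho^j\log\frac{\rho^j}\rho,\qquad I_t(x):=\frac12\sum_j\int_M\rho^j\Big|\nabla_y\log\frac{\rho^j}\rho\Big|^2.$$
The heat equation gives $\partial_tJ_t=-I_t$, and so
\begin{equation}\label{eq:fisher}
\int_0^{1/2}\int_\Omega I_t\,dx\,dt<\infty.
\end{equation}

Next we differentiate in $x$. The densities are smooth in $y$ and bounded away from zero. They are integrals of the heat kernel against $\mu^j_x$, so along almost every line they are absolutely continuous as maps into $C(M)$. Let $v^j$ be the minimal velocity of $H_t\mu^j$. Then \eqref{eq:continuity} gives
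$$\partial_iJ_t=\frac12\sum_j\int_M\partial_i\rho^j\,\log\frac{\rho^j}\rho=\frac12\sum_j\int_M\rho^j\Big\langle\nabla_y\log\frac{\rho^j}\rho,\,v^j_i\Big\rangle.$$
Observe that $\sum_j\rho^j\nabla_y\log(\rho^j/\rho)=0$. We may therefore replace $v^j$ in this formula by $v^j-\bar v$, where
$$\bar v:=\frac{\rho^0v^0+\rho^1v^1}{2\rho}.$$
This $\bar v$ is a velocity for $H_t\mu$. Using \eqref{eq:contraction} and \eqref{eq:equality},
$$\frac12\sum_j\int_M\rho^j|v^j-\bar v|^2=\frac12\sum_je_{H_t\mu^j}-\int_M\rho|\bar v|^2\le\exp(2Kt)\,e_\mu-e_{H_t\mu}.$$
By Cauchy-Schwarz and Proposition \ref{prop:heat}, for each $\Omega'\Subset\Omega$ we get
$$\Big(\int_{\Omega'}|\nabla J_t|\Big)^2\le C\,t|\log t|\int_\Omega I_t.$$
The function $1/(t|\log t|)$ is not integrable at $0$. So by \eqref{eq:fisher} the right hand side tends to zero along some sequence $t\to0$. As $J_t\to J(\mu^0,\mu^1)$ in $L^1(\Omega)$, the limit has vanishing distributional gradient on the connected set $\Omega$.
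\end{proof}

Weak convergence at the boundary is not enough to force this constant to be zero. The following lemma improves it to convergence in norm.

\begin{lemma}\label{lem:strong}
Suppose that $\nu_l\to\nu$ in $\PM$, that $\nu$ is absolutely continuous, and that $\limsup\F_1(\nu_l)\le\F_1(\nu)$. Then $\|\nu_l-\nu\|\to0$.
\end{lemma}

\begin{proof}
Let $\rho_l,\rho$ be the densities of the absolutely continuous parts, and put
$$Q(a,b)=U_1(a)+U_1(b)-2U_1\big(\tfrac{a+b}2\big)\ge0.$$
The hypothesis and lower semicontinuity imply
$$\int_MQ(\rho_l,\rho)=\F_1(\nu_l)+\F_1(\nu)-2\F_1\big(\tfrac{\nu_l+\nu}2\big)\to0.$$
By strict convexity, $Q(a,b)$ strictly increases as $a$ moves away from $b$. Hence $\rho_l\to\rho$ in measure. Since $\nu=\rho\vol$ and both measures have mass one, $\|\nu_l-\nu\|=2\int(\rho-\rho_l)_+$. This tends to zero by dominated convergence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:unique}]
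Let $c$ be the constant in Proposition \ref{prop:constant}. We must show that $c=0$, which is immediate in case (2).

In case (1), apply Proposition \ref{prop:max} to $\F_1$ and each $\mu^j$. The Poisson integral converges to $\F_1(\gamma_\tau)$ along almost every normal. The Green potential has zero trace, so its integral over $\partial\Omega_s$ tends to zero. By Fubini's theorem we can thus find $s_l\to0$ such that, for almost every $\tau$, the points $x_l=\tau_{s_l}$ satisfy
$$J(\mu^0_{x_l},\mu^1_{x_l})=c,\qquad\mu^j_{x_l}\to\gamma_\tau,\qquad\limsup_l\F_1(\mu^j_{x_l})\le\F_1(\gamma_\tau)$$
for $j=0,1$. Choose such a $\tau$ with $\gamma_\tau$ absolutely continuous. By Lemma \ref{lem:strong} both sequences converge to $\gamma_\tau$ in norm, and so $c\le\|\mu^0_{x_l}-\mu^1_{x_l}\|\to0$.
\end{proof}

\section{Variations in the Domain}\label{sec:domain}

Let $\mu$ be harmonic with minimal velocity $v$, and let $n\ge2$. Define
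$$g_{ij}(x):=\int_M\langle v_i,v_j\rangle\,d\mu_x,\qquad e:=\tr g=e_\mu.$$
Thus $g$ is an integrable field of positive semidefinite matrices. We begin with the usual stationarity identity.

\begin{lemma}[First Variation]\label{lem:first}
In the sense of distributions $\dv g=\frac12\nabla e$. That is,
\begin{equation}\label{eq:first}
\int\Big(e\dv\xi-2\sum_{i,j}g_{ij}\partial_i\xi_j\Big)=0\quad\text{for all }\xi\in C_c^\infty(\Omega,\R^n).
\end{equation}
\end{lemma}

\begin{proof}
For small $\epsilon$, the map $\Phi(x)=x+\epsilon\xi(x)$ is a diffeomorphism of $\Omega$. The map $\mu\circ\Phi$ has the same trace as $\mu$, and its energy is at most $\int\tr(D\Phi^T(g\circ\Phi)D\Phi)$, with equality at $\epsilon=0$. Change variables and differentiate at $\epsilon=0$.
\end{proof}

\begin{proposition}[Second Variation]\label{prop:second}
For every $\eta\in C_c^\infty(\Omega)$ and every smooth vector field $b$ on $\Omega$,
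\begin{equation}\label{eq:second}
\int e\dv(\eta^2b)\le\int\Big(|\nabla\eta|^2e+\eta^2|b|^2e+(n-2)\,\eta^2g(b,b)\Big).
\end{equation}
\end{proposition}

\begin{proof}
Let $Z$ be uniformly distributed on the sphere of radius $\sqrt n$ in $\R^n$, so that $\EE Z=0$ and $\EE ZZ^T=I$. For small $\epsilon$, the random map $\Phi(x)=x+\epsilon\eta(x)Z$ is a diffeomorphism of $\Omega$ equal to the identity off $\supp\eta$. We compare $\mu$ with the mixture
$$\tilde\mu_x:=\EE\,\mu_{\Phi(x)},$$
which has the same trace.\medskip

\noindent{\bf Step 1: } A bound for the energy of $\tilde\mu$.\medskip

Let $f\in\mathcal D$ and $u=\mu(f)\in H^1(\Omega)$. For any continuous field $A(x)$ of antisymmetric matrices we have
\begin{equation}\label{eq:rotation}
\EE\big[\nabla u(\Phi(x))\cdot A(x)Z\big]=0\quad\text{for almost every }x.
\end{equation}
Indeed, suppose first that $u$ is smooth. If $\epsilon\eta(x)=0$ then \eqref{eq:rotation} follows from $\EE Z=0$. Otherwise it follows by differentiating $\EE\,u(x+\epsilon\eta\exp(sA)Z)$, which is independent of $s$. The general case is obtained by approximation in $H^1$.

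Let $\mathbf e_1,\dots,\mathbf e_n$ be the standard basis, and put
$$A_k:=\mathbf e_kb^T-b\,\mathbf e_k^T,\qquad B_k:=(\partial_k\eta)I+\eta A_k,\qquad w_k:=\mathbf e_k+\epsilon B_kZ.$$
By the chain rule, \eqref{eq:rotation} and \eqref{eq:continuity},
$$\partial_k\tilde\mu_x(f)=\EE\big[\nabla u(\Phi(x))\cdot w_k\big]=\EE\int_M\Big\langle\nabla f,\sum_i(w_k)_i\,v_i(\Phi(x),\cdot)\Big\rangle\,d\mu_{\Phi(x)}.$$
Hence $2\partial_k\tilde\mu_x(f)-\tilde\mu_x(|\nabla f|^2)\le\EE\,g_{\Phi(x)}(w_k,w_k)$. Proposition \ref{prop:basics}(1) and minimality now give
\begin{equation}\label{eq:comparison}
\int e\le E(\tilde\mu)\le L_\epsilon(g):=\EE\int\sum_kg_{\Phi(x)}(w_k,w_k)\,dx.
\end{equation}

\noindent{\bf Step 2: } Expansion in $\epsilon$.\medskip

After the change of variables $x'=\Phi(x)$ we have $L_\epsilon(g)=\int\tr(gT_\epsilon)\,dx'$. Here $T_\epsilon(x')$ does not depend on $g$, is smooth in $(\epsilon,x')$, is even in $\epsilon$, and equals $I$ when $\epsilon=0$ or $x'\notin\supp\eta$. Therefore
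$$L_\epsilon(g)=\int e+\epsilon^2L(g)+O(\epsilon^4),$$
where $L(g)$ is the pairing of $g$ with a smooth compactly supported matrix field. It is enough to identify $L$ on smooth symmetric fields $g$, since the resulting formula then holds for integrable $g$ in the sense of distributions. For smooth $g$ with trace $e$, Taylor expansion gives
$$L(g)=\int\Big(\tfrac12\eta^2\Delta e+2\eta\sum_{i,j,k}(B_k)_{ij}\,\partial_jg_{ki}+\sum_k\tr(gB_kB_k^T)\Big).$$
From the definitions,
\begin{align*}
2\eta\sum_{i,j,k}(B_k)_{ij}\,\partial_jg_{ki}&=\nabla(\eta^2)\cdot\dv g+2\eta^2\,b\cdot(\nabla e-\dv g),\\
\sum_kB_kB_k^T&=|\nabla\eta|^2I+\eta^2\big(|b|^2I+(n-2)\,bb^T\big).
\end{align*}
For our $g$ we may substitute $\dv g=\frac12\nabla e$ by Lemma \ref{lem:first}. The terms $\frac12\eta^2\Delta e$ and $\nabla(\eta^2)\cdot\dv g$ then cancel after integration, leaving
$$L(g)=\int\Big(-e\dv(\eta^2b)+|\nabla\eta|^2e+\eta^2|b|^2e+(n-2)\,\eta^2g(b,b)\Big).$$
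By \eqref{eq:comparison} this is non-negative.
\end{proof}

\section{The Regularity Theorem}\label{sec:regular}

We keep the notation of the previous section.

\begin{proof}[Proof of Theorem \ref{thm:regular}(1)]
As $g(b,b)\le|b|^2e$, inequality \eqref{eq:second} implies
$$\int e\dv(\eta^2b)\le\int\big(|\nabla\eta|^2+(n-1)\eta^2|b|^2\big)e.$$
This family of inequalities is linear in $e$, is translation invariant, and holds for positive constants. So for small $\delta$ it also holds for $e_\delta$, the mollification of $e$ at scale $\delta$ plus the constant $\delta$. Taking $b=-\nabla e_\delta/(2(n-1)e_\delta)$ near $\supp\eta$, we find
$$\int\eta^2\frac{|\nabla e_\delta|^2}{4(n-1)e_\delta}\le\int|\nabla\eta|^2e_\delta.$$
Since $\sqrt{e_\delta}\to\sqrt e$ in $L^2_{loc}$, the result follows by letting $\delta\to0$.
\end{proof}

When $n=5$ this does not suffice for continuity, and we combine \eqref{eq:second} with \eqref{eq:first}.

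\begin{proposition}\label{prop:decay}
Let $n\in\{3,4,5\}$ and $\alpha=(6-n)/5$, and suppose $B_1\subset\Omega$. Then for an absolute constant $C$,
$$\int_{B_{1/2}}|x|^{2-n-2\alpha}e\le C\int_{B_1}e.$$
\end{proposition}

\begin{proof}
Put
$$a=\frac{3n-8}{10},\qquad\lambda=\frac{(n-2)a^2}{4a+4}.$$
Both are positive, and $2a+2=n-2+2\alpha$. Fix $\chi\in C_c^\infty(B_1)$ equal to $1$ on $B_{1/2}$. For $0<\delta<1$ let
$$q=\sqrt{|x|^2+\delta^2},\qquad\eta=\chi q^{-a},\qquad b=\frac{ax}{q^2},\qquad\xi=\frac{\eta^2x}{q^2}.$$
We insert these into \eqref{eq:second} and \eqref{eq:first}. Outside $B_{1/2}$ all the integrands are bounded by $Ce$, uniformly in $\delta$. On $B_{1/2}$, write $\theta=|x|^2/q^2\in[0,1)$ and $p=g(x,x)/q^2$. There we have
$$|\nabla\eta|^2=\eta^2|b|^2=a^2\theta q^{-2a-2},\qquad\eta^2b=a\xi,\qquad\nabla\xi=q^{-2a-2}\Big(I-(2a+2)\frac{xx^T}{q^2}\Big).$$
So \eqref{eq:second} and \eqref{eq:first} give, respectively,
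\begin{align*}
\int_{B_{1/2}}q^{-2a-2}\Big(\big(an-(4a^2+2a)\theta\big)e-(n-2)a^2p\Big)&\le C\int_{B_1}e,\\
\int_{B_{1/2}}q^{-2a-2}\Big(\big(n-2-(2a+2)\theta\big)e+(4a+4)p\Big)&\le C\int_{B_1}e.
\end{align*}
Add $\lambda$ times the second inequality to the first. The terms in $p$ cancel. The coefficient of $q^{-2a-2}e$ is decreasing in $\theta$, so it is at least
$$c_n:=a(n-2-4a)-\lambda(2a+4-n).$$
Explicitly,
$$c_3=\tfrac3{50}-\tfrac3{1100},\qquad c_4=\tfrac4{25}-\tfrac8{175},\qquad c_5=\tfrac7{50}-\tfrac{147}{1700},$$
and each of these exceeds $1/20$. Now let $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:regular}(2)]
By translation and scaling we may take $x_0=0$ and $r=1$. We claim that
\begin{equation}\label{eq:morrey}
\int_{B_s(x)}e\le Cs^{n-2+2\alpha}\int_{B_2}e\quad\text{for }x\in B_{3/2}\text{ and }s\le\tfrac14.
\end{equation}
For $n=3,4,5$ this follows from Proposition \ref{prop:decay}, rescaled to $B_{1/2}(x)$. For $n=2$, part (1) and the Sobolev inequality bound the $L^p(B_{7/4})$ norm of $\sqrt e$ by its $L^2(B_2)$ norm, for every finite $p>2$. H\"older's inequality then gives \eqref{eq:morrey} with $\alpha=1-2/p$.

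For $\sigma\in\PM$ put $u_\sigma(x)=W(\mu_x,\sigma)$. By Proposition \ref{prop:basics}(2), $u_\sigma\in H^1$ and $|\nabla u_\sigma|^2\le e$. Morrey's lemma and \eqref{eq:morrey} yield
$$|u_\sigma(x)-u_\sigma(x')|\le C|x-x'|^\alpha\Big(\int_{B_2}e\Big)^{1/2}$$
for $x,x'$ outside a null subset of $B_1$. The supremum of the left hand side over a countable dense set of $\sigma$ is $W(\mu_x,\mu_{x'})$. As $\PM$ is complete, $\mu$ has a representative for which the estimate holds everywhere.
\end{proof}

\section{An Explicit Example in Dimension Six and Higher}\label{sec:example}

Let $n\ge6$ and let $\Omega$ be the unit ball. Write $\hat x=x/|x|$ and
$$E_0:=\int_\Omega\frac{n-1}{|x|^2}\,dx=\frac{n-1}{n-2}\vol(S^{n-1}),$$
which is the energy of $x\mapsto\delta_{\hat x}$.

\subsection{The Sphere}

We exhibit a solution of Brenier's dual problem. For $x\ne0$ and $y\in S^{n-1}$ put $c=\hat x\cdot y$ and
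$$\varphi(x,y):=\frac{y+(c+c_0)\hat x}{|x|}\in\R^n,\qquad c_0:=\frac{7-3n}{2(n-2)}.$$
One computes $|x|^2\dv_x\varphi=(n-3)c+(n-2)c_0$. The differential in $y$ is the restriction of $|x|^{-1}(I+\hat x\hat x^T)$ to $y^\perp$, so $|x|^2|\nabla_y\varphi|^2=n+2-3c^2$. Consequently
\begin{equation}\label{eq:calibration}
2\dv_x\varphi+|\nabla_y\varphi|^2=-\frac{2(n-6)(1-c)+3(1-c)^2}{|x|^2}\le-\frac{3(1-c)^2}{|x|^2}.
\end{equation}
Also $2\varphi(\tau,\tau)\cdot\tau=(n-1)/(n-2)$ for $\tau\in\partial\Omega$.

\begin{proof}[Proof of Theorem \ref{thm:sharp}(1)]
Let $\mu$ have finite energy, minimal velocity $v$ and trace $\delta_\tau$. Apply the divergence theorem to the field $\int\varphi(x,y)\,d\mu_x(y)$ on $\Omega\setminus B_\delta$, and let $\delta\to0$. The flux through $\partial B_\delta$ is $O(\delta^{n-2})$. So by Proposition \ref{prop:basics}(3),
\begin{equation}\label{eq:lower}
\begin{split}
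E_0&=2\iint\Big(\dv_x\varphi+\sum_i\langle\nabla_y\varphi_i,v_i\rangle\Big)d\mu_x\,dx\\
&\le E(\mu)+\iint\big(2\dv_x\varphi+|\nabla_y\varphi|^2\big)\,d\mu_x\,dx.
\end{split}
\end{equation}
By \eqref{eq:calibration} we get $E(\mu)\ge E_0$. Equality forces $c=1$ almost everywhere, which means $\mu_x=\delta_{\hat x}$.
\end{proof}

\subsection{Euclidean Targets}

To move this example into Euclidean space, we realize the sphere as the base of a submersion whose total space is nearly flat.

\begin{proof}[Proof of Theorem \ref{thm:sharp}(2)]
Let $N\ge3$ and $R=\sqrt{N/2}$. Give matrices the Hilbert-Schmidt norm, and set
$$Y=\{R(g_1,\dots,g_N):g_j\in SO(n)\}\subset\R^{Nn^2}.$$
Define $\pi:Y\to S^{n-1}$ by $\pi(R(g_1,\dots,g_N))=g_1\cdots g_N\mathbf e_1$. An antisymmetric $X$ satisfies $|Xz|\le|X|/\sqrt2$ for unit vectors $z$. By Cauchy-Schwarz, the operator norm of $d\pi$ is therefore at most $1$. Let $M_N$ be a ball containing $Y$.\medskip

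\noindent{\bf Step 1: } The boundary values.\medskip

Use the partial products $h_j=g_1\cdots g_j$ as coordinates on $Y$. Let $\gamma_\tau$ be the law under which the $h_j$ are independent, $h_1,\dots,h_{N-1}$ are Haar distributed, and $h_N$ is uniform on $\{h:h\mathbf e_1=\tau\}$.

A unit speed great circle has the form $\tau(s)=\exp(sX)\tau$ with $|X|=\sqrt2$. The motion $h_j\mapsto\exp(sjX/N)h_j$ carries $\gamma_\tau$ to $\gamma_{\tau(s)}$. It moves each $g_j=h_{j-1}^{-1}h_j$ at speed $\sqrt2/N$, and hence moves the points of $Y$ at unit speed. So $\gamma$ is $1$-Lipschitz, and $x\mapsto\gamma_{\hat x}$ has energy at most $E_0$. Let $\mu^N$ be a harmonic interpolation of $\gamma$. Then $E(\mu^N)\le E_0$.\medskip

\noindent{\bf Step 2: } An approximate dual solution.\medskip

Let $d=\dist(\cdot,Y)$. On $\{d<R\}$ the nearest point projection to $Y$ is given by the polar decomposition of each block. It is smooth, and its differential has operator norm at most $(1-d/R)^{-1}$. Let $\Pi$ be its composition with $\pi$, and put
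$$\chi=\big(1-R^{-1}\sqrt{1+d^2}\big)_+^2.$$
This is a $C^1$ function supported in $\{d<R\}$. It satisfies $|\nabla\chi|\le2/R$ and $\chi\|d\Pi\|^2\le1$, and it equals $(1-1/R)^2$ on $Y$.

Let $\tilde\varphi(x,y)=\chi(y)\varphi(x,\Pi y)$, and now write $c=\hat x\cdot\Pi y$. With constants $C$ depending only on $n$, we have
$$|\nabla_y\tilde\varphi|\le\sqrt\chi\,|(\nabla_y\varphi)(x,\Pi y)|+\frac{C}{R|x|}.$$
So by \eqref{eq:calibration},
$$2\dv_x\tilde\varphi+|\nabla_y\tilde\varphi|^2\le\frac{-3\chi(1-c)^2+C/R}{|x|^2}.$$
Repeat \eqref{eq:lower} for $\tilde\varphi$ and $\mu^N$. The left hand side becomes $(1-1/R)^2E_0$, and so
\begin{equation}\label{eq:close}
\iint\chi\,(1-c)^2\,d\mu^N_x\,dx\le C/R.
\end{equation}

\noindent{\bf Step 3: } Conclusion.\medskip

The function $\mu^N(\chi)$ has trace $(1-1/R)^2$ and Dirichlet integral at most $4E_0/R^2$. It therefore tends to $1$ in $L^2(\Omega)$ as $N\to\infty$. Since $|\Pi y-\hat x|^2=2(1-c)$, this and \eqref{eq:close} show that
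$$\int\chi\,\Pi\,d\mu^N_x\to\hat x\quad\text{in }L^1(\Omega).$$
The maps $\chi\Pi$ are $3$-Lipschitz. A common modulus of continuity for the $\mu^N$ near the origin would thus be inherited by $\hat x$, which is impossible.
\end{proof}

\section{Interpolation of Sets}\label{sec:sets}

\begin{proof}[Proof of Theorem \ref{thm:BM}]
(1) Here we may take $K=0$. By Lemma \ref{lem:renyi} and Proposition \ref{prop:max},
$$-\F_\epsilon(\mu_x)\ge\int_{\partial\Omega}\big(\epsilon+\vol(A_\tau)^{-1}\big)^{-1/m}\,d\omega_x(\tau)$$
for almost every $x$. When $n\le5$ this extends to every $x$, because $\mu$ is continuous and $\F_\epsilon$ is lower semicontinuous. Let $\rho_x$ be the density of the absolutely continuous part of $\mu_x$. By H\"older's inequality,
$$-\F_\epsilon(\mu_x)\le\int_{\{\rho_x>0\}}\rho_x^{1-1/m}\le\vol(A_x)^{1/m}.$$
Now let $\epsilon\to0$ along a sequence.\medskip

(2) Fix a unit vector $u\in\R^m$. Let $h\in C^\infty(\overline\Omega)$ be harmonic, with $h(\tau)\ge\max_{y\in C_\tau}y\cdot u$ on $\partial\Omega$. Let $\zeta:\R\to\R$ be smooth, with $\zeta=0$ on $(-\infty,0]$ and $\zeta'>0$ on $(0,\infty)$. Below, $\zeta$ and $\zeta'$ are evaluated at $y\cdot u-h(x)$. By Proposition \ref{prop:basics}(3), the function $\Theta(x)=\int\zeta\,d\mu_x$ lies in $H_0^1(\Omega)$, and
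$$\partial_i\Theta=\int\zeta'\,(v_i\cdot u-\partial_ih)\,d\mu_x.$$

The image of $\mu_x$ under $y\mapsto y+\epsilon\zeta u$ is a map with trace $\gamma$. By Proposition \ref{prop:basics}(1) and (3), its energy is at most
$$\iint\sum_i\big|v_i+\epsilon\zeta'\,(v_i\cdot u-\partial_ih)\,u\big|^2d\mu_x\,dx.$$
By Remark \ref{rmk:existence}, $\mu$ remains harmonic when the ball $M$ is enlarged. Hence the derivative at $\epsilon=0$ vanishes, that is,
$$\iint\sum_i\zeta'\,(v_i\cdot u)(v_i\cdot u-\partial_ih)\,d\mu_x\,dx=0.$$
Subtracting the identity $\int\nabla h\cdot\nabla\Theta=0$, we obtain
$$\iint\sum_i\zeta'\,(v_i\cdot u-\partial_ih)^2\,d\mu_x\,dx=0.$$
Thus $\nabla\Theta=0$, and so $\Theta=0$. In other words $A_x\subset\{y:y\cdot u\le h(x)\}$ for almost every $x$, and for every $x$ if $\mu$ is continuous.

The support function of $C_x$ in the direction $u$ is the harmonic extension of that of $C_\tau$. It is therefore a uniform limit of functions $h$ as above. Letting $u$ range over a countable dense set gives $A_x\subset C_x$.
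\end{proof}

\begin{thebibliography}{99}

\bibitem{AG} L. Ambrosio and N. Gigli. A user's guide to optimal transport. In \emph{Modelling and Optimisation of Flows on Networks}, Lecture Notes in Math. 2062, Springer, 2013.

\bibitem{AGS} L. Ambrosio, N. Gigli and G. Savar\'e. \emph{Gradient Flows in Metric Spaces and in the Space of Probability Measures}. Second edition, Birkh\"auser, 2008.

\bibitem{AT} L. Ambrosio and D. Trevisan. Well-posedness of Lagrangian flows and continuity equations in metric measure spaces. \emph{Anal. PDE} 7 (2014).

\bibitem{Br91} Y. Brenier. Polar factorization and monotone rearrangement of vector-valued functions. \emph{Comm. Pure Appl. Math.} 44 (1991).

\bibitem{Br03} Y. Brenier. Extended Monge-Kantorovich theory. In \emph{Optimal Transportation and Applications}, Lecture Notes in Math. 1813, Springer, 2003.

\bibitem{BCL} H. Brezis, J.-M. Coron and E. H. Lieb. Harmonic maps with defects. \emph{Comm. Math. Phys.} 107 (1986).

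\bibitem{CFRS} X. Cabr\'e, A. Figalli, X. Ros-Oton and J. Serra. Stable solutions to semilinear elliptic equations are smooth up to dimension 9. \emph{Acta Math.} 224 (2020).

\bibitem{CMS} D. Cordero-Erausquin, R. J. McCann and M. Schmuckenschl\"ager. A Riemannian interpolation inequality \`a la Borell, Brascamp and Lieb. \emph{Invent. Math.} 146 (2001).

\bibitem{DS} S. Daneri and G. Savar\'e. Eulerian calculus for the displacement convexity in the Wasserstein distance. \emph{SIAM J. Math. Anal.} 40 (2008).

\bibitem{DL} R. J. DiPerna and P.-L. Lions. Ordinary differential equations, transport theory and Sobolev spaces. \emph{Invent. Math.} 98 (1989).

\bibitem{GKO} N. Gigli, K. Kuwada and S. Ohta. Heat flow on Alexandrov spaces. \emph{Comm. Pure Appl. Math.} 66 (2013).

\bibitem{GO} N. Gigli and S. Ohta. First variation formula in Wasserstein spaces over compact Alexandrov spaces. \emph{Canad. Math. Bull.} 55 (2012).

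\bibitem{JK} W. J\"ager and H. Kaul. Rotationally symmetric harmonic maps from a ball into a sphere and the regularity problem for weak solutions of elliptic systems. \emph{J. Reine Angew. Math.} 343 (1983).

\bibitem{KS} N. J. Korevaar and R. M. Schoen. Sobolev spaces and harmonic maps for metric space targets. \emph{Comm. Anal. Geom.} 1 (1993).

\bibitem{La} H. Lavenant. Harmonic mappings valued in the Wasserstein space. \emph{J. Funct. Anal.} 277 (2019).

\bibitem{LMTV} H. Lavenant, L. Monsaingeon, L. Tamanini and D. Vorotnikov. Convex functions defined on metric spaces are pulled back to subharmonic ones by harmonic maps. \emph{Calc. Var. Partial Differential Equations} 63 (2024).

\bibitem{Lin} F.-H. Lin. A remark on the map $x/|x|$. \emph{C. R. Acad. Sci. Paris S\'er. I Math.} 305 (1987).

\bibitem{Mc97} R. J. McCann. A convexity principle for interacting gases. \emph{Adv. Math.} 128 (1997).

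\bibitem{Mc01} R. J. McCann. Polar factorization of maps on Riemannian manifolds. \emph{Geom. Funct. Anal.} 11 (2001).

\bibitem{MS} M. Muratori and G. Savar\'e. Gradient flows and evolution variational inequalities in metric spaces. I: Structural properties. \emph{J. Funct. Anal.} 278 (2020).

\bibitem{RW1} J. Ross and D. Witt Nystr\"om. Interpolation, Prekopa and Brunn-Minkowski for $F$-subharmonicity. arXiv:2206.00576.

\bibitem{RW2} J. Ross and D. Witt Nystr\"om. Harmonic interpolation and a Brunn-Minkowski theorem for random determinants. arXiv:2310.09697.

\bibitem{Sa} G. Savar\'e. Gradient flows and diffusion semigroups in metric spaces under lower curvature bounds. \emph{C. R. Math. Acad. Sci. Paris} 345 (2007).

\bibitem{SGB} J. Solomon, L. Guibas and A. Butscher. Dirichlet energy for analysis and synthesis of soft maps. \emph{Computer Graphics Forum} 32 (2013).

\bibitem{Vi} C. Villani. \emph{Optimal Transport: Old and New}. Springer, 2009.

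\end{thebibliography}

\end{document}
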